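\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumitem}
\setenumerate{label=(\roman*),topsep=2pt,itemsep=2pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\pt}{[\mathrm{pt}]}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Finite groups and rationally connected symplectic manifolds]{Every finite group is the fundamental group of a rationally connected symplectic manifold}
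\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pieloch proved that a closed symplectic manifold with a non-zero genus zero Gromov--Witten invariant with two point insertions has finite fundamental group, and asked whether this group can be non-trivial. We show that every finite group occurs, in every even dimension from fourteen on. The basic examples are symplectic blow-ups of projective manifolds that are not rationally connected, so symplectic rational connectedness is not a birational invariant. We also show that if the curve class of the invariant is indecomposable, then the manifold is simply connected and has the rational cohomology ring of complex projective space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

All symplectic manifolds below are closed, connected and of positive dimension. We use the terminology of Pieloch \cite{Pie}.

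\begin{defn}
A symplectic manifold $(X,\Omega)$ is \emph{enumeratively rationally connected} if some genus zero Gromov--Witten invariant
\begin{equation}\label{eq:RC}
\GW^A_{0,r+2}(\pt,\pt,A_1,\dots,A_r)
\end{equation}
is non-zero. The class $A$ is \emph{$\Omega$-indecomposable} if, for some $\Omega$-tame $J$, it is not a sum of two or more classes of non-constant $J$-holomorphic spheres.
\end{defn}

Pieloch showed that such a manifold has finite fundamental group, and asked whether the group can be non-trivial \cite[Theorem 1.3 and Question 1.4]{Pie}. Our main result says that finiteness is the only restriction.

\begin{thm}\label{thm:main}
For every finite group $G$ and every $n\geq 7$, there is a $2n$-dimensional symplectic manifold $X$ with $\pi_1(X)\cong G$ whose point class is not nilpotent in small quantum homology. In particular, $X$ is enumeratively rationally connected.
\end{thm}

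The theorem and its proof have the following consequences.

\begin{thm}\label{thm:cor}
\begin{enumerate}
\item A group is the fundamental group of an enumeratively rationally connected symplectic manifold if and only if it is finite.
\item There is a projective manifold that is not enumeratively rationally connected, but has a symplectic blow-up that is.
\end{enumerate}
\end{thm}

When the class $A$ in \eqref{eq:RC} is indecomposable, Pieloch also showed that $b_2(X)=1$. In that case his question has the opposite answer, and the whole rational cohomology ring is determined.

\begin{thm}\label{thm:indec}
Suppose that $\dim X=2n$ and that \eqref{eq:RC} is non-zero for an $\Omega$-indecomposable class $A$. Then $X$ is simply connected, $H^*(X;\IQ)\cong H^*(\IC\IP^n;\IQ)$ as graded rings, and $c_1(A)=n+1$.
\end{thm}

These results compare with algebraic geometry as follows. A smooth projective variety in which any two points are joined by a chain of rational curves is simply connected \cite{Cam,KMM}, and this kind of connectedness is a birational invariant. Both facts fail symplectically. Hu, Li and Ruan proved that symplectic uniruledness is invariant under blow-up and blow-down, and speculated that the same holds for rational connectedness \cite{HLR}. The problem is raised again in \cite{HR,LR,Tia}, and \cite{HR} records positive results for blow-ups along points and along some submanifolds with convex normal bundle. Theorem \ref{thm:cor}(ii) settles it in the negative. Theorem \ref{thm:indec} is a topological analogue of the characterization of projective space in \cite{CMS}.

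In dimension at most four, enumeratively rationally connected manifolds are rational, hence simply connected (see \cite{LR}). We do not settle the dimensions in between.

\begin{quest}
Which finite groups occur in real dimensions $6$, $8$, $10$ and $12$?
\end{quest}

\begin{rem}
We define Gromov--Witten invariants by virtual fundamental classes, as in \cite{HS,Hir}. Pieloch uses the pseudocycles of Cieliebak and Mohnke \cite{CM}, for which we do not know a reference for associativity of the quantum product. The proofs of Theorems \ref{thm:main} and \ref{thm:indec} apply to any construction with the four standard properties listed in Section \ref{sec:axioms}. So that both directions of Theorem \ref{thm:cor}(i) concern the same invariants, we reprove finiteness for our definition in Lemma \ref{lem:finite}.
\end{rem}

\subsection{Idea of proof}

Let $B$ be a projective threefold with $\pi_1(B)=G\neq 1$, and let $M\to B$ be a $\IP^4$-bundle. No rational variety maps holomorphically onto $B$. However, for a suitable $B$ there is a \emph{smooth} map $f\colon Z\to B$ of positive degree, where $Z$ is a blow-up of $\IP^3$. This is where the finiteness of $G$ is needed. By Gromov's $h$-principle, $f$ lifts up to homotopy to a symplectic embedding $Z\subset M$.

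Two general points $p,p'\in M$ are now joined by a chain of three spheres: a line in a fibre from $p$ to $Z$, a line in $Z$, and a line in a fibre from $Z$ to $p'$. These chains make no net contribution to the invariants of $M$. We show that they do contribute to the invariants of the blow-up $X$ of $M$ along $Z$, which has the same fundamental group. We choose $M$ so that $c_1(M)$ vanishes on $Z$. Dimension counts then reduce the links of the chain to explicit regular families, and associativity of the quantum product joins the links together.

Blowing up a submanifold supplied by the $h$-principle is the method by which McDuff built simply connected non-K\"ahler manifolds \cite{McD}. The calculation was suggested by Iritani's decomposition theorem \cite{Iri} (see \cite{Cai} for the symplectic setting), by which the quantum cohomology of a blow-up contains copies of that of its centre. The new point is that the point class of $X$ can have a non-nilpotent component in those copies when $M$ is not rationally connected. We do not use the decomposition theorem itself. The proof of Theorem \ref{thm:indec} starts from Pieloch's sphere bundle and replaces his Gysin sequence by the ring structure of a Thom space.

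\subsection{Outline of paper}

Section \ref{sec:proof} defines $X$ and proves Theorems \ref{thm:main} and \ref{thm:cor}, using results from the later sections. Section \ref{sec:GW} lists the properties of Gromov--Witten invariants that we need and proves Theorem \ref{thm:indec}. Section \ref{sec:spheres} studies holomorphic spheres in $X$. Section \ref{sec:AT} contains the topological lemmas.

\section{Proof of main result}\label{sec:proof}

\begin{notn}\label{notn:X}
Fix a finite group $G$.
\begin{enumerate}
\item By Serre \cite[Proposition 15]{Ser}, $G$ acts freely and algebraically on a smooth complete intersection $\wt B$ of complex dimension three. By the Lefschetz theorem, $\wt B$ is simply connected, has torsion-free homology, and has $b_2=1$. Put $B=\wt B/G$ and fix an ample class $h\in H^2(B;\IZ)$.
\item Let $Z$ be the blow-up of $\IP^3$ along a smooth plane curve $C$ of degree $c$, with hyperplane class $H$ and exceptional divisor $D$. The class $\theta=H+(cH-D)$ is ample, since the linear systems of its two summands together embed $Z$. By Lemma \ref{lem:dominate}, we can fix $c\geq 39$, an integer $\mu\geq1$ and a smooth map $f\colon Z\to B$ with $f^*h=\mu\theta$. Then $\deg f>0$. Put
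\[ \sigma=\mu c,\qquad m=\mu(c+1). \]
\item Let $V=K_B\oplus\sO^{3}$ and let $M=\IP(V\oplus\sO)$ be the bundle of lines. Write $\xi$ for the class of the divisor $\IP(V)$, so that $c_1(M)=5\xi$. Fix an integer $\lambda\geq2$ and a K\"ahler form $\omega$ in the class $\lambda h+\xi$.
\item By Lemma \ref{lem:embed}, the composition of $f$ with the zero section of $V$ is homotopic to an embedding $Z\subset M$ such that $\omega|_Z$ is a K\"ahler form on $Z$. Thus $h|_Z=\mu\theta$ and $\xi|_Z=0$, and $Z$ has intersection number $\deg f$ with a fibre of $M\to B$. The normal bundle $\nu$ has rank four, and $c_1(\nu)=-c_1(Z)$.
\item Let $\pi\colon (X,\Omega)\to M$ be the symplectic blow-up along $Z$ (Construction \ref{con:J}). Write $E=\IP(\nu)$ for the exceptional divisor and $E_z\cong\IP^3$ for its fibre over $z\in Z$.
\end{enumerate}
We have $\dim X=14$, $\pi_1(X)\cong\pi_1(M)\cong G$ and $c_1(X)=5\xi-3E$. The even rational homology $H_{\mathrm{ev}}(X)$ has dimension $4\cdot5+3\cdot6=38$.
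\end{notn}

\begin{notn}
We use rational coefficients, identify homology with cohomology, and grade by homological degree. We write $x\cdot y$ for the intersection product and $\langle x,y\rangle$ for the intersection pairing. The \emph{type} of $A\in H_2(X;\IZ)$ is
\[ (a,d,k)=(h\cdot A,\ \xi\cdot A,\ E\cdot A). \]
It determines $A$ modulo torsion, and $c_1(A)=5d-3k$. Define $(x*y)_{a,d,k}$ by requiring that its pairing with $w$ be the sum of $\GW^A_{0,3}(x,y,w)$ over all $A$ of type $(a,d,k)$. Then
\begin{equation}\label{eq:deg}
\deg\,(x*y)_{a,d,k}=\deg x+\deg y-14+10d-6k .
\end{equation}
By Lemma \ref{lem:spheres}(i), this class vanishes unless $d\geq0$ and $\lambda a+d\geq0$. Hence
\[ x*y=\sum_{a,d,k}s^at^d\,(x*y)_{a,d,k} \]
defines a product on $H_{\mathrm{ev}}(X)\otimes\IQ((s))[[t]]$, and no negative powers of $s$ accompany $t^0$ or $t^1$. It is a specialization of the small quantum product. So it is commutative and associative, and $\langle x*y,w\rangle=\langle x,y*w\rangle$. We write $\circ$ for its reduction modulo $t$, a product on $H_{\mathrm{ev}}(X)[[s]]$.

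For $1\leq i\leq4$, let $w_i$ be the class of a linear subspace $\IP^{4-i}\subset E_z$. Thus $w_4=\pt$, and $w_i\cdot E=-w_{i+1}$ for $i\leq3$. Let $\sW$ be the four-dimensional span of the $w_i$. Let $\zeta\in H_6(X)$ be dual to the pull-back of the class dual to $[Z]$.
\end{notn}

The following proposition, proved in Section \ref{sec:counts}, contains all the curve counts that we need.

\begin{prop}\label{prop:counts}
\begin{enumerate}
\item For all $x$, we have $\pt\circ x=\langle\pt,x\rangle\pt$.
\item If $\Sigma\in H_2(X)$ and $\Sigma\cdot E=0$, then $\Sigma\circ E=0$.
\item Modulo $s^\sigma$, the space $\sW\otimes\IQ[s]/(s^\sigma)$ is an ideal for $\circ$, and
\[ w_i\circ h\equiv0,\quad w_1\circ E\equiv-w_2,\quad w_2\circ E\equiv-w_3,\quad w_3\circ E\equiv\pm w_1-w_4. \]
\item We have $\langle w_1\circ h,w_2\rangle=\pm m\,s^m+O(s^{m+1})$.
\item The sum of $\GW^A_{0,2}(\pt,\zeta)$ over all $A$ of type $(0,1,0)$ is $\deg f$.
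\end{enumerate}
\end{prop}

\begin{lem}\label{lem:nonnil}
The element $x=w_3\circ E$ is not nilpotent for $\circ$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:counts}(iii), $x=\pm w_1-w_4+s^\sigma x'$ with $x'\in H_{\mathrm{ev}}(X)[[s]]$, and $y=s^{-\sigma}x\circ h$ also lies in $H_{\mathrm{ev}}(X)[[s]]$. We have $w_4\circ h=0$ by (i), and $h\circ w_2=O(s^\sigma)$ by (iii). Since $m-\sigma=\mu<\sigma$, part (iv) gives
\begin{equation}\label{eq:y}
\langle y\circ w_2,[X]\rangle=\pm s^{-\sigma}\langle w_1\circ h,w_2\rangle+\langle x',h\circ w_2\rangle=\pm m\,s^{\mu}+O(s^{\mu+1}).
\end{equation}

Suppose that $x$ is nilpotent. Then $y$ is a nilpotent element of a $38$-dimensional algebra over $\IQ((s))$, so $y^{\circ38}=0$. Consider the module $\sW\otimes\IC[s]/(s^\sigma)$. By (i) and (iii), $E$ acts on it by a constant matrix with characteristic polynomial $T(T^3\mp1)$, which has four distinct roots. The action of $y$ commutes with this matrix, so it is diagonal in a basis of eigenvectors. Each diagonal entry has vanishing $38$th power in $\IC[s]/(s^\sigma)$, so it vanishes to order at least $\sigma/38>\mu$. Therefore $y\circ w_2\equiv0$ modulo $s^{\mu+1}$, which contradicts \eqref{eq:y}.
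\end{proof}

By Proposition \ref{prop:counts}(i), we can write
\[ \pt*E=t\,v+O(t^2),\qquad v\in H_{\mathrm{ev}}(X)[[s]]. \]
By \eqref{eq:deg}, the term of type $(a,1,k)$ has degree $8-6k$, so only $k=-1,0,1$ can occur. By the divisor axiom, the terms with $k=0$ vanish, and the term of type $(a,1,1)$ is a multiple of the class $A_a\in H_2(X)$ of that type. Thus
\begin{equation}\label{eq:v}
v=R(s)\,[X]+\sum_{a\geq0}N_as^aA_a,\qquad R(s)\in\IQ[[s]],\quad N_a\in\IQ.
\end{equation}

\begin{lem}\label{lem:v}
The element $v$ is non-zero.
\end{lem}

\begin{proof}
Suppose that $v=0$, and write $\pt*\xi=t\,v'+O(t^2)$. By the divisor axiom, the terms of $v'$ with $k=\pm1$ agree up to sign with those of $v$, so they vanish. Modulo $s$, we therefore have $v'\equiv\Phi$, where
\[ \Phi=(\pt*\xi)_{0,1,0}\in H_8(X). \]
The coefficient of $t$ in the identity $(\pt*\xi)*E=(\pt*E)*\xi$ gives $v'\circ E=v\circ\xi=0$. Reduce this modulo $s$ and take the part of degree six. By \eqref{eq:deg}, the result is $\Phi\cdot E=0$. Lemma \ref{lem:blowup} now gives $\langle\Phi,\zeta\rangle=0$. But $\langle\Phi,\zeta\rangle=\deg f>0$, by the divisor axiom and Proposition \ref{prop:counts}(v).
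\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $v$ is not nilpotent for $\circ$. By Proposition \ref{prop:counts}(i), the map $x\mapsto\langle\pt,x\rangle$ is a ring homomorphism to $\IQ[[s]]$. It sends $v$ to $R(s)$, so the claim holds if $R(s)\neq0$. If $R(s)=0$, then $N(s)=\sum_aN_as^a$ is non-zero by Lemma \ref{lem:v}. Since $(A_a+w_3)\cdot E=0$, Proposition \ref{prop:counts}(ii) and \eqref{eq:v} give
\[ v\circ E=-N(s)\,w_3\circ E, \]
and the claim follows from Lemma \ref{lem:nonnil}.

Consequently, for every $j\geq 1$,
\[ \pt^{*j}*E^{*j}=t^j\,v^{\circ j}+O(t^{j+1})\neq0 . \]
So the point class is not nilpotent. In particular $\pt*\pt\neq0$, which means that some invariant $\GW^A_{0,3}(\pt,\pt,A_1)$ is non-zero. This proves the theorem for $n=7$. For $n>7$, take $X\times\IC\IP^{n-7}$. The point class of projective space is invertible in quantum homology, so the product formula shows that the point class of the product is not nilpotent.
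\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cor}]
Part (i) follows from Theorem \ref{thm:main} and Lemma \ref{lem:finite}. For (ii), take $G\neq1$ in Notation \ref{notn:X}. Suppose that $M$ had a non-zero invariant \eqref{eq:RC}. Applying (G4) below to the integrable complex structure shows that any two points of $M$ are joined by a chain of rational curves. Then $M$ is simply connected \cite{Cam,KMM}, which is false. On the other hand, its blow-up $X$ is enumeratively rationally connected.
\end{proof}

\section{Gromov--Witten invariants}\label{sec:GW}

\subsection{Properties of the invariants}\label{sec:axioms}

In this section $(X,\Omega)$ is any symplectic manifold of dimension $2n$, and $J$ is an $\Omega$-tame almost complex structure. The invariant $\GW^A_{0,r}(A_1,\dots,A_r)$ is the pairing of $\prod_i\ev_i^*A_i$ with the virtual fundamental class of the space of genus zero stable maps. We use the following properties; see \cite{HS,Hir}.

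\begin{enumerate}[label=(G\arabic*)]
\item The invariant is independent of $J$. It vanishes unless
\[ \textstyle\sum_i(2n-\deg A_i)=2n+2c_1(A)+2r-6. \]
The three-point invariant with $A=0$ is the triple intersection number.
\item (Divisor axiom.) For $A\neq0$, inserting a further class $Y$ of codimension two multiplies the invariant by $Y\cdot A$.
\item The small quantum product is associative, and the small quantum homology of a product of manifolds is the tensor product of those of the factors.
\item Suppose that $A_i$ is carried by a compact set $Y_i$. Let $\sK$ be the set of stable maps of class $A$ whose $i$th marked point lies in $Y_i$ for every $i$. If $\sK$ is empty, the invariant is zero. If every element of $\sK$ is simple and regular and has smooth domain, the invariant is the integral of $\prod_i\ev_i^*\alpha_i$ over the manifold of all such maps. Here $\alpha_i$ is a closed form dual to $A_i$ and supported sufficiently close to $Y_i$.
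\end{enumerate}
Property (G4) expresses that the virtual class lives on the moduli space and restricts to the ordinary fundamental class on its regular locus.

The next lemma is Pieloch's finiteness theorem, for this definition of the invariants.

\begin{lem}\label{lem:finite}
If $\pi_1(X)$ is infinite, then every invariant \eqref{eq:RC} vanishes.
\end{lem}

\begin{proof}
Let $\wt X$ be the universal cover and put $Q=(\wt X\times\wt X)/\pi_1(X)$. This is the space of paths in $X$ modulo homotopy with fixed endpoints. The domain of a genus zero stable map is simply connected, so a path between the first two marked points defines a continuous lift of $(\ev_1,\ev_2)$ to $Q$. Since $Q$ is a connected non-compact $4n$-manifold, $H^{4n}(Q;\IQ)=0$. Hence $\ev_1^*\pt\cup\ev_2^*\pt=0$.
\end{proof}

\subsection{Indecomposable classes}

\begin{proof}[Proof of Theorem \ref{thm:indec}]
Choose a generic $J$ for which $A$ is indecomposable, and let $\sM$ be the space of parametrized $J$-spheres of class $A$. These are simple and regular. The spaces
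\[ \widehat\sM_j=\big(\sM\times(\IP^1)^j\big)/\mathrm{PGL}_2(\IC) \]
are closed oriented manifolds; see \cite[Section 3.2]{Pie} and \cite[Lemma 7.1.8]{MS}. By (G4), applied to generic cycles, they compute the invariants of class $A$.

Let $p$ be a regular value of the evaluation map $\widehat\sM_1\to X$, and let $P$ be its preimage. It is a closed manifold of dimension $2c_1(A)-4$. The restriction of $\widehat\sM_2$ to $P$ is an oriented $S^2$-bundle with a section, and the second evaluation map sends this section to $p$. Collapsing the section gives a map $e\colon T\to X$, where $T$ is the Thom space of a complex line bundle over $P$. Let $\vartheta$ be the Thom class and $\psi\in H^2(P)$ the Euler class, so that $\vartheta^2=\psi\vartheta$.

In this proof we use real cohomology with its usual grading. For a class $x$ of positive degree write $e^*x=x'\vartheta$, and put $x'=0$ in degree zero. Thus $x'$ is the integral of $e^*x$ along the fibre. For $x,y$ of positive degree we have
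\begin{equation}\label{eq:thom}
(xy)'=x'y'\psi,\qquad [\Omega]'=\Omega(A)>0 .
\end{equation}
The invariant \eqref{eq:RC} equals $\pm\int_P\pt'A_1'\cdots A_r'$, so $\pt'\neq0$.

Let $x\neq0$ have degree strictly between $0$ and $2n$, and choose $y$ with $xy=\pt$. By \eqref{eq:thom}, $x'\psi\neq0$, and hence $x[\Omega]\neq0$. So multiplication by $[\Omega]$ is injective in all degrees less than $2n$. It follows that each odd cohomology group injects into $H^{2n+1}(X)=0$ and each even one injects into $H^{2n}(X)=\IR$. Therefore
\[ H^*(X;\IR)=\IR[\Omega]/(\Omega^{n+1}), \]
and the rational cohomology ring is that of $\IC\IP^n$.

By \eqref{eq:thom}, $([\Omega]^j)'=\Omega(A)^j\psi^{j-1}$ for $j\geq1$. So $\psi^n=0$, the class $\pt'$ is a multiple of $\psi^{n-1}$, and each $A_i'$ is a multiple of a power of $\psi$. The integral over $P$ can be non-zero only if $\dim P=2n-2$. Thus $c_1(A)=n+1$.

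Finally, $T$ is simply connected, so $e$ lifts to a map $\wt e\colon T\to\wt X$ to the universal cover. Since $e^*\pt\neq0$, the map $\wt e^{\,*}$ is non-zero on $H^{2n}(\wt X)$. Hence $\wt X$ is closed, and the calculation of the cohomology applies to $\wt X$ as well. Both $X$ and $\wt X$ have Euler characteristic $n+1$, so the covering has degree one.
\end{proof}

\section{Holomorphic spheres in the blow-up}\label{sec:spheres}

We return to Notation \ref{notn:X}.

\subsection{The almost complex structure}

\begin{con}\label{con:J}
Identify $\nu$ with the symplectic orthogonal of $TZ$ and give it a compatible Hermitian structure. Fix a line $L_0\subset\IP^3$ disjoint from $C$, and regard it as a curve in $Z$. The bundle $\nu|_{L_0}$ has rank four and degree $-4$. So there is a unitary connection on $\nu$ that induces the holomorphic structure $\sO(-1)^{4}$ on $\nu|_{L_0}$. The same then holds on every line $L$ close to $L_0$, because the condition $H^0(L,\nu|_L)=0$ is open and characterizes this splitting type.

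The connection and the complex structure of $Z$ define an almost complex structure on the total space of $\nu$. A holomorphic curve for it consists of a holomorphic curve $u$ in $Z$ and a holomorphic section of $u^*\nu$. Identify a small closed disc bundle in $\nu$ with a tubular neighbourhood $U$ of $Z$, by a map whose derivative along $Z$ is the identity. For small $U$ the structure is tamed by $\omega$. Extend it to an $\omega$-tame structure $J_0$ on $M$.

Let $X$ be obtained by blowing up the origin in each fibre of $U\to Z$. Put $\wt U=\pi^{-1}(U)$. The connection lifts $J_0$ to $X$ in such a way that $\pi$ and the projection $\rho\colon\wt U\to Z$ are holomorphic. Choose a closed form $\tau$ dual to $-E$ that restricts to a Fubini--Study form on each $E_z$. The function $\pi^*\omega(\,\cdot\,,J_0\,\cdot\,)$ is non-negative on the unit tangent bundle, and vanishes only on vectors tangent to the fibres $E_z$. On those vectors $\tau(\,\cdot\,,J_0\,\cdot\,)$ is positive. By compactness,
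\[ \Omega=\pi^*\omega+\epsilon\tau \]
tames $J_0$ for small $\epsilon>0$. This is the symplectic blow-up of \cite{McD}.

Finally, let $J$ be a small generic perturbation of $J_0$ on $M\smallsetminus U=X\smallsetminus\wt U$. It is tame on both $M$ and $X$, and $\pi$ remains holomorphic. By \cite[Theorem 3.1.6 and Remark 3.2.3]{MS}, we may assume that every simple sphere in $M$ not contained in $U$, and every simple sphere in $X$ not contained in $\wt U$, is regular.
\end{con}

\subsection{Inner and outer spheres}

Call a non-constant $J$-sphere in $X$ \emph{inner} if it lies in $\wt U$, and \emph{outer} otherwise.

An inner sphere has $d=0$. It projects to a holomorphic sphere $u$ in $Z$, and $a=\mu\,\theta\cdot[u]$. If $u$ is constant with value $z$, then the sphere lies in $E_z$, because a ball contains no non-constant spheres.

Near $E$, an outer sphere is given by a holomorphic section of the pulled-back tautological line bundle, and this section has isolated zeros. So an outer sphere has $k\geq0$, with equality exactly when it misses $E$. In the same way, a sphere in $M$ that is not contained in $U$ lifts to an outer sphere in $X$, and the lift has $k\geq1$ if the sphere meets $Z$. The unparametrized simple outer spheres of type $(a,d,k)$ form a manifold of real dimension
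\begin{equation}\label{eq:dim}
8+10d-6k .
\end{equation}

Call $z\in Z$ \emph{good} if it lies neither on $D$ nor on the proper transform of the plane containing $C$, and if $E_z$ meets no outer sphere with $d=0$.

\begin{lem}\label{lem:spheres}
\begin{enumerate}
\item Every non-constant sphere has $d\geq0$ and $\lambda a+d\geq0$. If $a=d=0$, then it lies in a fibre of $E$ and has $k<0$.
\item The outer spheres with $d=0$ are covered by the images of countably many manifolds of dimension at most $10$. Almost every point of $Z$ is good.
\item Let $z$ be good. A stable map with $d=0$ that meets $E_z$ either lies in $E_z$, or has an inner component whose projection $u$ to $Z$ is non-constant and passes through $z$. This component has $a\geq\sigma\,(H\cdot[u])\geq\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Every non-constant sphere covers a simple one. For a simple outer sphere, \eqref{eq:dim} is non-negative and $k\geq0$, so $d\geq0$. The number $\lambda a+d$ is the area of the projection to $M$. If it vanishes, that projection is constant. This proves (i).

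Simple outer spheres with $d=0$ and one marked point form manifolds of dimension $10-6k$. Those that meet $E$ have $k\geq1$, so they form manifolds of dimension at most $4<\dim Z$. Sard's theorem gives (ii).

For (iii), suppose that the stable map does not lie in $E_z$. By connectedness, some component meets $E_z$ without lying in it. By (i) this component has $d=0$, so it is inner, and its projection $u$ is non-constant and passes through $z$. Since $u$ does not lie in $D$, we have $H\cdot[u]\geq1$. Since it does not lie in the proper transform of the plane, which has class $H-D$, we have $(H-D)\cdot[u]\geq0$. Now use $\theta=cH+(H-D)$.
\end{proof}

\begin{lem}\label{lem:regular}
The following spheres in $X$ are regular and have $k=-1$:
\begin{enumerate}
\item the lines in the fibres of $E$;
\item the constant sections of $E|_L=\IP(\sO(-1)^4)=L\times\IP^3$, for $L$ a line close to $L_0$.
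\end{enumerate}
\end{lem}

\begin{proof}
Let $T^vE$ be the vertical tangent bundle of $E$. The linearized operator preserves the pull-back of the filtration $T^vE\subset TE\subset TX$, and on each graded piece it is a Dolbeault operator. In case (i) the three pieces are
\[ \sO(2)\oplus\sO(1)^2,\qquad\sO^3,\qquad\sO(-1). \]
In case (ii) the first two are interchanged. None of them has first cohomology, and the degree of the last one is $k$.
\end{proof}

\subsection{The curve counts}\label{sec:counts}

\begin{proof}[Proof of Proposition \ref{prop:counts}(i) and (ii)]
By Lemma \ref{lem:spheres}(ii), a generic point or surface in $X\smallsetminus\wt U$ meets no non-constant sphere with $d=0$. By (G4), multiplication by its class under $\circ$ is therefore classical. This gives (i). A class in $H_2(X;\IZ)$ with zero intersection with $E$ is represented by a surface in $X\smallsetminus\wt U$, which gives (ii).
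\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:counts}(iii)]
Represent $w_i$ in $E_z$ for a good point $z$. By Lemma \ref{lem:spheres}, a stable map with $d=0$ and $a<\sigma$ that meets $E_z$ lies in $E_z$, and so has $a=0$. By (G4), for any class $x$, the product $w_i\circ x$ pairs to zero modulo $s^\sigma$ with every class carried by $X\smallsetminus E_z$. By duality its coefficients modulo $s^\sigma$ lie in the image of $H_*(E_z)$, which is $\sW$. This proves that we have an ideal.

It also shows that only the types $(0,0,-j)$ with $j\geq0$ contribute modulo $s^\sigma$. For $x=h$, the classical term $w_i\cdot h$ vanishes, and the other terms vanish by the divisor axiom.

For $x=E$ and $i\leq3$, the classical term is $-w_{i+1}$. The term with $j\geq1$ has degree $6-2i+6j$ by \eqref{eq:deg}. It lies in $\sW$, so it vanishes unless $i=3$ and $j=1$. The stable maps of type $(0,0,-1)$ are the lines in the fibres of $E$, which are regular. Lines with two distinct marked points are parametrized by the complement of the diagonal in $E\times_ZE$. Given $y\in H_8(X)$, represent $w_3$ and $y$ by disjoint cycles. The class $w_3$ restricts to minus the point class of $E$, so (G4) gives
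\[ \GW_{0,2}(w_3,y)=\pm\int_{E\times_ZE}w_3|_E\times y|_E=\pm\langle w_1,y\rangle . \]
By the divisor axiom, the remaining term of $w_3\circ E$ is $\pm w_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:counts}(iv)]
Choose good points $z\neq z'$ such that the line $L$ through them is close to $L_0$. Represent $w_1$ by $E_z$ and $w_2$ by a plane in $E_{z'}$. By \eqref{eq:deg}, only the types $(a,0,-1)$ contribute. By the divisor axiom, the coefficient of $s^a$ is $a$ times the sum of the invariants $\GW^A_{0,2}(w_1,w_2)$ of that type.

Consider a stable map of type $(a,0,-1)$, with $a\leq m$, whose marked points lie in $E_z$ and $E_{z'}$. Lemma \ref{lem:spheres}(iii) gives an inner component for $z$ and one for $z'$, each with $a\geq\sigma$. All components have $a\geq0$, and $2\sigma>m$. So these two components coincide, and their projection to $Z$ has $H$-degree one. That projection is therefore an isomorphism onto $L$. Since $\mu\,\theta\cdot L=m$, we get $a=m$.

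This component lies in $E$, because $\nu|_L=\sO(-1)^4$ has no non-zero holomorphic sections. It is thus the graph of a map $L\to\IP^3$ of some degree $j\geq0$, and it has $k=-1-j$. Any other non-constant component has $a=d=0$, and hence $k<0$. The total value of $k$ is $-1$, so $j=0$ and there are no other components.

Hence the set $\sK$ of such stable maps is empty for $a<m$. For $a=m$ it is the space $\IP^3$ of constant sections over $L$, which are regular by Lemma \ref{lem:regular}. Nearby spheres have $k<0$, so they also lie in $E$, and they are the constant sections over nearby lines. Near $\sK$, the map $(\rho\circ\ev_1,\rho\circ\ev_2)$ to $Z\times Z$ is therefore a submersion with fibre $\sK$ over $(z,z')$.

Let $\Theta$ be a Thom form of $E$, and let $\upsilon_z,\upsilon_{z'}$ be top-degree forms on $Z$ of integral one, supported near $z$ and $z'$. Then $w_1$ and $w_2$ are dual to $\Theta\wedge\rho^*\upsilon_z$ and $-\Theta^2\wedge\rho^*\upsilon_{z'}$. Both evaluation maps pull $\Theta$ back to minus the hyperplane class of $\sK\cong\IP^3$. By (G4), the invariant is $\pm1$.
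\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:counts}(v)]
Let $N_M$ be the sum of the invariants $\GW^A_{0,2}(\pt,[Z])$ of $M$ over the classes with $(a,d)=(0,1)$. For the integrable structure, the spheres in these classes are the lines in the fibres of $M\to B$. They are regular, and those through a point sweep out its fibre once. So $N_M=\deg f$.

Now use $J$. The classes in question have area one, and $[\omega]$ is integral. So each stable map in such a class has a single non-constant component, which is simple. It is not contained in $U$, since $\xi|_U=0$, and hence it is regular.

Choose $p\in M\smallsetminus U$ generically. By \eqref{eq:dim}, the spheres in $X$ of type $(0,1,k)$ through $p$ form a manifold of dimension $6-6k$. So they have $k\leq1$, and only countably many have $k=1$. Let $Z'$ be a generic perturbation of $Z$ in $M$. By general position, it misses $Z$, the point $p$, and the images of these countably many spheres. It represents $[Z]$ in $M$ and $\zeta$ in $X$.

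Consider a sphere in $M$ with $(a,d)=(0,1)$ that passes through $p$ and meets $Z'$. Its lift to $X$ cannot have $k\geq1$, so the sphere misses $Z$. Conversely, consider a stable map in $X$ of type $(0,1,0)$ that passes through $p$ and meets $Z'$. Exactly one of its components has non-constant projection to $M$, and any other non-constant components lie in fibres of $E$. The first component must pass through $p$ and meet $Z'$, so it has $k=0$. It therefore misses $E$, and there are no other components.

Thus the two constrained moduli spaces coincide. They consist of regular spheres in the almost complex manifold $X\smallsetminus E=M\smallsetminus Z$. By (G4), the required sum equals $N_M=\deg f$.
\end{proof}

\section{Some topological lemmas}\label{sec:AT}

We keep Notation \ref{notn:X}. Cohomology has its usual grading in this section.

\begin{lem}\label{lem:dominate}
For all sufficiently large $c$, there are a smooth map $f\colon Z\to B$ and an integer $\mu\geq1$ with $f^*h=\mu\theta$.
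\end{lem}

\begin{proof}
By Wall \cite[Theorem 1]{Wal}, a closed simply connected smooth $6$-manifold with torsion-free homology is the connected sum of a manifold with $H_3=0$ and copies of $S^3\times S^3$. Write
\[ \wt B=B_0\mathbin{\#}g\,(S^3\times S^3),\qquad Z=Z_0\mathbin{\#}g'\,(S^3\times S^3). \]
Here $g'=(c-1)(c-2)/2$ is the genus of $C$, and we take $c$ so large that $g'\geq g$. Let $h_0$ be the generator of $H^2(B_0;\IZ)=H^2(\wt B;\IZ)$ of which $h$ pulls back to a positive multiple.

We first construct a map $\IC\IP^3\to B_0$ under which $h_0$ pulls back to a positive multiple of the hyperplane class. The homotopy fibre $F$ of $h_0\colon B_0\to\IC\IP^\infty$ is the circle bundle with Euler class $h_0$. It is a simply connected rational homology $7$-sphere, so $\pi_i(F)$ is finite for $i\leq6$. The obstructions to lifting $\IC\IP^3\to\IC\IP^\infty$ to $B_0$ lie in the finite groups $H^{2i}(\IC\IP^3;\pi_{2i-1}(F))$ with $i\leq3$. Raising the homogeneous coordinates to the $N$th power is a cellular self-map of $\IC\IP^3$ that multiplies this group by $N^i$. Precomposing with such maps kills the obstructions in turn.

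Since $\dim Z_0=6$, the class $\theta$ is induced by a map $Z_0\to\IC\IP^3$. By composition we obtain $f_0\colon Z_0\to B_0$ such that $f_0^*h_0$ is a positive multiple of $\theta$. Let $\delta$ be its degree.

A superscript $\circ$ will denote the complement of an open disc. Since $Z_0^\circ$ retracts to a $5$-complex, we may assume that $f_0(Z_0^\circ)\subset B_0^\circ$. Let $\alpha'\in\pi_5(Z_0^\circ)$ and $\alpha\in\pi_5(B_0^\circ)$ be the boundary spheres. The Hurewicz theorem gives $\pi_6(B_0,B_0^\circ)=\IZ$, and hence $(f_0)_*\alpha'=\delta\alpha$.

Up to homotopy, $Z^\circ$ is the wedge of $Z_0^\circ$ with $3$-spheres $x_i',y_i'$ for $i\leq g'$, and its boundary sphere is $\alpha'+\sum_i[x_i',y_i']$. Similarly, $\wt B^\circ$ is the wedge of $B_0^\circ$ with $3$-spheres $x_i,y_i$ for $i\leq g$. Extend $f_0|_{Z_0^\circ}$ to $Z^\circ$ by sending $x_i'\mapsto\delta x_i$ and $y_i'\mapsto y_i$ for $i\leq g$, and by collapsing the remaining spheres. By bilinearity of the Whitehead product, the boundary sphere of $Z^\circ$ goes to
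\[ \delta\Big(\alpha+\sum_i[x_i,y_i]\Big), \]
which is null-homotopic in $\wt B$. So the map extends to $Z\to\wt B$, and $h_0$ still pulls back to a positive multiple of $\theta$. Compose with $\wt B\to B$ and smooth the result.
\end{proof}

We use the following theorem of Gromov; see \cite[Section 3.4.2]{Gro} and \cite[Theorem 12.1.1]{EM}. Let $j\colon Z\to M$ be a smooth embedding between closed symplectic manifolds, with $\dim M\geq\dim Z+4$ and $j^*[\omega]=[\omega_Z]$. Suppose that $dj$ is homotopic, through injective bundle maps $TZ\to j^*TM$, to a bundle map that pulls $\omega$ back to $\omega_Z$. Then $j$ is isotopic to an embedding that pulls $\omega$ back to $\omega_Z$.

\begin{lem}\label{lem:embed}
The composition of $f$ with the zero section $B\to M$ is homotopic to an embedding that pulls $\omega$ back to a K\"ahler form on $Z$.
\end{lem}

\begin{proof}
The zero section misses $\IP(V)$, so $[\omega]$ pulls back to $\lambda\mu\theta$. Choose a K\"ahler form $\omega_Z$ in this ample class. Since $14>2\cdot6$, the map is homotopic to a smooth embedding $j$. The space of linear symplectic injections $\IR^6\to\IR^{14}$ is homotopy equivalent to $U(7)/U(4)$, which is $8$-connected. So there is a bundle map $TZ\to j^*TM$ that pulls $\omega$ back to $\omega_Z$. The space of all linear injections $\IR^6\to\IR^{14}$ is $7$-connected, so this bundle map is homotopic to $dj$ through injective ones. Gromov's theorem applies.
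\end{proof}

\begin{lem}\label{lem:blowup}
If $\Phi\in H_8(X)$ satisfies $\Phi\cdot E=0$, then $\langle\Phi,\zeta\rangle=0$.
\end{lem}

\begin{proof}
Regard $\Phi$ as a class in $H^6(X)$, and put $\eta=-E|_E\in H^2(E)$. The ring $H^*(E)$ is free over $H^*(Z)$ with basis $1,\eta,\eta^2,\eta^3$. Write
\[ \Phi|_E=y_0\eta^3+y_1\eta^2+y_2\eta+y_3,\qquad y_i\in H^{2i}(Z). \]
Pushing $\Phi\cdot E$ forward to $M$ gives $y_0[Z]=0$. Since $[Z]\neq0$, we get $y_0=0$. Restricting $\Phi\cdot E$ to $E$ then gives $y_1\eta^3+y_2\eta^2+y_3\eta=0$. Hence $\Phi|_E=0$. The cohomology class dual to $\zeta$ vanishes on $X\smallsetminus E$, so $\zeta$ lies in the image of $H_6(E)$. Therefore $\langle\Phi,\zeta\rangle=0$.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[Cai26]{Cai} J. Cai, \emph{The quartic threefold is symplectically irrational}, arXiv:2605.29143.

\bibitem[Cam91]{Cam} F. Campana, \emph{On twistor spaces of the class $\mathcal C$}, J. Differential Geom. 33 (1991).

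\bibitem[CM07]{CM} K. Cieliebak and K. Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. 5 (2007).

\bibitem[CMS02]{CMS} K. Cho, Y. Miyaoka and N. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002).

\bibitem[EM02]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[Gro86]{Gro} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Hir23]{Hir} A. Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem[HLR08]{HLR} J. Hu, T.-J. Li and Y. Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).

\bibitem[HR08]{HR} J. Hu and Y. Ruan, \emph{Positive divisors in symplectic geometry}, arXiv:0802.0590.

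\bibitem[HS24]{HS} A. Hirschi and M. Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, Selecta Math. 30 (2024).

\bibitem[Iri23]{Iri} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[KMM92]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. 1 (1992).

\bibitem[LR09]{LR} T.-J. Li and Y. Ruan, \emph{Symplectic birational geometry}, arXiv:0906.3265.

\bibitem[McD84]{McD} D. McDuff, \emph{Examples of simply-connected symplectic non-K\"ahlerian manifolds}, J. Differential Geom. 20 (1984).

\bibitem[MS12]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem[Pie22]{Pie} A. Pieloch, \emph{Fundamental groups of rationally connected symplectic manifolds}, arXiv:2212.07882.

\bibitem[Ser58]{Ser} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.

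\bibitem[Tia12]{Tia} Z. Tian, \emph{Symplectic geometry of rationally connected threefolds}, Duke Math. J. 161 (2012).

\bibitem[Wal66]{Wal} C. T. C. Wall, \emph{Classification problems in differential topology V: On certain $6$-manifolds}, Invent. Math. 1 (1966).

\end{thebibliography}

\end{document}
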